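\documentclass[11pt,reqno]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\setlist{nosep}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Mod}{Mod}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ssm}{\smallsetminus}

\title{From branching to quasiisometric rigidity of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
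We prove that the Torelli group of a closed orientable surface of genus at least three is quasiisometrically rigid. Its quasiisometry group is the extended mapping class group, and every finitely generated group quasiisometric to it is, modulo a finite normal subgroup, commensurable with it. The same holds for the Johnson kernel in genus at least four, and for every finitely generated term of the Johnson filtration in genus at least seven.

The main step is a rigidity theorem for maps from products of trees that are only assumed to be Lipschitz and boundedly many-to-one. Branching makes such a map undistorted on random subtrees, and this brings it within reach of the theory of top-rank flats.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Many of the known theorems on quasiisometric rigidity are proved by following flats of the largest possible dimension. This requires a good geometric model for the group, in which those flats are undistorted and of top rank. The method therefore says little about distorted subgroups, even when the ambient group is very well understood.

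The purpose of this paper is to show that enough branching can make up for both distortion and a deficit in rank. We use this to prove quasiisometric rigidity for the \emph{Torelli group} $\I$, the kernel of the action of the mapping class group $\Mod(S)$ on $H_1(S;\mathbb Z)$. Here and throughout, $S$ is a closed oriented surface of genus $g\ge3$.

\subsection{History and motivation}

Top-rank quasiflats are at the heart of the rigidity theorems for symmetric spaces and Euclidean buildings \cite{KL97}, for mapping class groups \cite{BKMM12,Ham05,BHS21}, and for many right-angled Artin groups \cite{Hua17}. Bowditch extended the rigidity of mapping class groups to quasiisometric embeddings in equal complexity \cite{Bow18}. Recently Bader--Bensaid--Petyt isolated the mechanism in the cubical setting: a quasiisometric embedding between CAT(0) cube complexes of equal rank sends sufficiently branching flats close to flats, and so induces a map of graphs at infinity \cite{BBP26}. Their theorems are our starting point. They have two hypotheses, that the map is undistorted and that the ranks agree, and both fail in the situation we consider.

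The Torelli group is finitely generated \cite{Joh83}, but it is at least exponentially distorted in $\Mod(S)$ \cite{BFP11}. A quasiisometry of $\I$ therefore gives, a priori, only a coarse embedding in $\Mod(S)$. Moreover, abelian subgroups of $\I$ have rank at most $2g-3$ \cite{Vau02}, whereas $\Mod(S)$ has rank $3g-3$.

On the other hand, $\I$ is known to be rigid in other senses. Its abstract commensurator is the extended mapping class group $\Mod^\pm(S)$ \cite{FI05,Kid11}. The same is true of the \emph{Johnson kernel} $\K$, which is the subgroup generated by twists about separating curves \cite{BM04,Kid11}, and of a large class of normal subgroups \cite{BM19}. Chifan--Kida proved measure-theoretic rigidity theorems for $\I$ and $\K$ \cite{CK15}. These arguments use a homomorphism or an invariant measure, and a quasiisometry provides neither. To our knowledge, quasiisometric rigidity was not known for $\I$ or $\K$ in any genus.

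\subsection{Main results}

Recall that $\K$ is finitely generated when $g\ge4$ \cite{EH18,CEP22}.

\begin{mthm}\label{mthm:torelli}
Let $H=\I$ and $g\ge3$, or let $H=\K$ and $g\ge4$.
\begin{enumerate}
\item Every quasiisometry $H\to H$ is at finite distance from conjugation by a unique element of $\Mod^\pm(S)$. Hence $\mathrm{QI}(H)\cong\Mod^\pm(S)$.
\item If a finitely generated group $\Lambda$ is quasiisometric to $H$, then there is a homomorphism $\Lambda\to\Mod^\pm(S)$ whose kernel is finite and whose image is commensurable with $H$.
\end{enumerate}
\end{mthm}

The proof uses little about $H$ beyond the fact that it has many elements with small support.

\begin{definition}\label{def:full}
A subgroup $H\le\I$ is \emph{full} if, for every connected essential subsurface $U$ with $\chi(U)\le-2$, it contains two elements that are supported in $U$ and restrict to independent pseudo-Anosov classes of $U$.
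\end{definition}

Every subgroup of $\I$ containing a term of the derived series of $\I$ is full (Lemma~\ref{lem:full}). This includes all terms of the Johnson filtration and of the lower central series, each of which is finitely generated once the genus is large enough \cite{CEP22}. We give subgroups the metric induced from $\Mod^\pm(S)$, so that finite generation is not needed. Between finitely generated groups, coarse equivalences are the same thing as quasiisometries.

\begin{mthm}\label{mthm:full}
Let $g\ge7$, and let $H$ and $H'$ be full subgroups of $\I$. Every coarse equivalence $H\to H'$ is at finite distance from conjugation by a unique element of $\Mod^\pm(S)$. In particular, $H$ and $H'$ are coarsely equivalent if and only if $H'$ is commensurable with a $\Mod^\pm(S)$--conjugate of $H$.

If $H$ is finitely generated, then the second conclusion of Theorem~\ref{mthm:torelli} holds for $H$.
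\end{mthm}

For example, when $g\ge7$ distinct terms of the Johnson filtration are never coarsely equivalent, because they are normal and their quotients are torsion-free.

Both theorems rest on a statement about products of trees, which needs no coarse inverse. Let $\B$ be the rooted binary tree. A map from a graph to $\I$ is \emph{$L$--regular} if it is $L$--Lipschitz for the word metric of $\I$ and its fibres have at most $L$ points. A \emph{tiling} of $S$ is a decomposition into $g-1$ subsurfaces of Euler characteristic $-2$; see Definition~\ref{def:tiling}. Each tiling supports a product of $g-1$ nonabelian free subgroups of $\I$. The following shows that there is no other place to put so much branching.

\begin{mthm}\label{mthm:products}
For every $L$--regular map $f\colon\B^{g-1}\to\I$ there is a tiling $\tau$ such that the tilings $f(p)^{-1}\tau$, for $p\in\B^{g-1}$, belong to a finite set depending only on $L$ and $g$. In particular, the image of $f$ lies in a finite neighbourhood of the stabiliser of $\tau$.

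There is no regular map $\B^g\to\I$.
\end{mthm}

As a consequence, every coarse embedding of a full subgroup in $\I$ induces a map on the pieces of tilings (Proposition~\ref{prop:induced}). We need a coarse inverse to show that this map comes from a mapping class, and we do not know whether every coarse embedding $\I\to\I$ is close to a conjugation.

\subsection{Strategy and main tools in the proofs}

\noindent\textbf{Step 1.}
We measure distances in $\Mod(S)$ using only projections to subsurfaces of Euler characteristic at most $-2$. This gives a metric $\hat d$ of rank $g-1$, which matches the number of tree factors. It discards annuli and one-holed tori, and we show that little is lost: the elements of $\I$ of length at most $n$ that are within $\hat d$--distance $\eps n$ of the identity have small exponential growth rate. Annuli are harmless because twist groups grow polynomially. One-holed tori are harmless because their curves are determined by homology, which $\I$ fixes.

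\smallskip\noindent\textbf{Step 2.}
Inside each factor of $\B^{g-1}$ we choose a random copy of a sparse tree $\Theta$. It branches rarely enough for a union bound to work, but often enough that its asymptotic cones branch at every point. By Step~1, a regular map is almost surely undistorted for $\hat d$ on $\Theta^{g-1}$, up to a sublinear error. It therefore induces biLipschitz embeddings of asymptotic cones, now in equal rank.

\smallskip\noindent\textbf{Step 3.}
By a theorem of Bowditch, these embeddings preserve medians. Back in $\Mod(S)$, this means that at each large scale the factors make progress in pairwise disjoint subsurfaces. Euler characteristic leaves no room to spare, so the subsurfaces form a tiling, which cannot change from one scale to the next. This proves Theorem~\ref{mthm:products}.

\smallskip\noindent\textbf{Concluding.}
A coarse equivalence now permutes the pieces of tilings and respects their stabilisers. From this we obtain an automorphism of a graph of curves or subsurfaces, to which theorems of Kida and Brendle--Margalit apply.

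\smallskip
Several ideas here have precedents. The passage from branching in the cone to a graph at infinity follows \cite{KL97,Bow18,BBP26}. Discarding subsurfaces in order to expose a new top rank appears in \cite{BHS21}, and products of trees are used to recognise subsurfaces in \cite{Bow20}. Exponential growth is used to find undistorted directions for coarse embeddings in \cite{HS17,Ben22}, and random walks are pushed through quasiisometries in \cite{GS21}. The new ingredients are the count in Step~1 and the random sparse trees of Step~2.

\subsection*{Outline of the article}

\begin{itemize}
\item Section~\ref{sec:prelim} collects background and introduces tilings.
\item Section~\ref{sec:count} carries out Step~1.
\item Section~\ref{sec:cone} carries out Step~3, for maps that are undistorted on $\Theta^{g-1}$.
\item Section~\ref{sec:random} carries out Step~2 and proves Theorem~\ref{mthm:products}.
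\item Section~\ref{sec:induced} constructs the induced maps of tiles.
\item Theorems~\ref{mthm:torelli} and~\ref{mthm:full} are proved in Section~\ref{sec:rigidity}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We write $k=g-1\ge2$, $G=\Mod(S)$, and $G^\pm=\Mod^\pm(S)$. Constants may depend on $S$ without mention. Fix a finite generating set of $\I$ and extend it to one of $G^\pm$. Let $d_\I$ and $d$ be the left-invariant word metrics, so that $d\le d_\I$ on $\I$.

\subsection{Coarse geometry}

A map $f$ is a \emph{coarse embedding} if there are nondecreasing unbounded \emph{control functions} $\rho_\pm$ with $\rho_-(d(x,y))\le d(f(x),f(y))\le\rho_+(d(x,y))$. It is a \emph{coarse equivalence} if its image is also coarsely dense. A quasiisometry between finitely generated subgroups of $G^\pm$ is a coarse equivalence for $d$, with control functions determined by its constants.

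We use two standard facts about subgroups $A,A'\le G^\pm$. First, $A$ lies in a finite neighbourhood of $A'$ if and only if $A\cap A'$ has finite index in $A$. Second, the intersection of finite neighbourhoods of $A$ and $A'$ lies in a finite neighbourhood of $A\cap A'$.

\subsection{Domains and tilings}

Curves and subsurfaces are essential and are considered up to isotopy. A \emph{domain} is a connected subsurface other than a pair of pants; annuli and $S$ itself are allowed. A curve \emph{cuts} a domain if it cannot be isotoped off it. If two distinct domains are not disjoint, then either they are nested or they \emph{overlap}, meaning that each is cut by the boundary of the other. We write $\Mod(U)\le G$ for the group of classes supported in $U$.

\begin{definition}[Large domains, tilings]\label{def:tiling}
A domain $U$ is \emph{large} if $\chi(U)\le-2$. Its \emph{closure} $\overline U$ is the union of $U$ with those components of $S\ssm U$ that are annuli.

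A \emph{tiling} is the set of complementary components of a multicurve such that every component has Euler characteristic $-2$ and no curve has the same component on both sides. A \emph{tile} is a member of some tiling.
\end{definition}

The domains that are not large are the annuli and the one-holed tori. A tiling consists of $k$ tiles, and any $k-1$ of them determine the last. If one tile is contained in another, then they are equal.

\begin{lemma}\label{lem:tilings}
There are at most $k$ pairwise disjoint large domains. If $U_1,\dots,U_k$ are such domains, then $\overline U_1,\dots,\overline U_k$ form a tiling. Every domain with Euler characteristic $-2$ and connected complement is a tile.
\end{lemma}

\begin{proof}
We have $\chi(S)=-2k$, and no essential subsurface has positive Euler characteristic. This gives the bound. In the case of equality, each $\chi(U_i)$ is $-2$ and the complement of the union consists of annuli. Those that join some $U_i$ to itself are absorbed in $\overline U_i$, and the cores of the others form the required multicurve.

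For the last statement, cut the complement into a connected planar surface, and decompose this into a linear chain of $2(k-1)$ pairs of pants. Grouping them in consecutive pairs gives $k-1$ further disjoint large domains.
\end{proof}

\subsection{Full subgroups}

The group $\I$ is torsion-free and its elements are \emph{pure} \cite{Iva92}. We use this in the following forms, for $x\in\I$.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I:power} If a nontrivial power of $x$ preserves a curve or a domain, then so does $x$. If $x$ preserves a multicurve, then it fixes each of its curves.
\item\label{I:form} Either $x$ is a multitwist, or it restricts to a pseudo-Anosov class on some domain $U$. In the latter case no curve fixed by $x$ cuts $U$.
\item\label{I:fill} If $x$ fixes each member of a family of curves that fills a non-annular domain $Z$, then $x$ is supported outside $Z$, up to twists about $\partial Z$.
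\end{enumerate}
The curves in a one-holed torus are determined by their classes in $H_1(S)$ up to sign. This gives one more property.
\begin{enumerate}[label=(I\arabic*),start=4]
\item\label{I:torus} If $x$ preserves a one-holed torus, then it fixes every curve in it.
\end{enumerate}

\begin{lemma}\label{lem:full}
Every subgroup of $\I$ that contains a term $\I^{(n)}$ of the derived series is full. In particular, $\I$ and $\K$ are full.
\end{lemma}

\begin{proof}
A large domain $U$ contains a four-holed sphere. The twists about two intersecting curves in that sphere generate a nonabelian free group $F$. The curves have algebraic intersection number zero, so $[F,F]\le\I$. Hence the normal subgroup $\I^{(n)}\cap\Mod(U)$ of $\Mod(U)$ contains a nonabelian free group. Its restriction to the interior of $U$ is an infinite normal subgroup of the pure mapping class group, and so contains two independent pseudo-Anosov classes \cite{Iva92}. Finally, $\K$ contains $[\I,\I]$.
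\end{proof}

If $H$ is full and $U$ is large, then $H\cap\Mod(U)$ contains a nonabelian free group, by ping-pong.

\subsection{Subsurface projections}

Fix a complete clean marking $m_0$. For a domain $U$ and $x,y\in G$, let $d_U(x,y)$ be the diameter of the union of the projections of $xm_0$ and $ym_0$ to the curve graph of $U$. Either argument may be replaced by a multicurve cutting $U$. These quantities are equivariant and satisfy the triangle inequality. There is a constant $B$ such that the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:hyp} We have $d_U(x,y)\le B\,d(x,y)+B$. Moreover, by hyperbolicity \cite{MM99,MM00},
\[
d_U(x,z)+d_U(y,w)\le\max\{d_U(x,y)+d_U(z,w),\ d_U(x,w)+d_U(y,z)\}+B.
\]
\item\label{P:beh} If $U$ and $U'$ overlap, then $\min\{d_U(x,\partial U'),d_{U'}(x,\partial U)\}\le B$ \cite{Beh06}.
\item\label{P:pin} If $\partial U'$ cuts $U$ and $d_U(x,\partial U')>d_U(x,y)+B$, then $d_{U'}(x,y)\le2B$. This follows from \ref{P:beh} if the domains overlap, and from the bounded geodesic image theorem \cite[Thm~3.1]{MM00} if $U'\subsetneq U$.
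\item\label{P:finite} For each $D$, only finitely many curves $\alpha$ satisfy $d_U(1,\alpha)\le D$ for all domains $U$ cut by $\alpha$. Indeed, such a curve lies in the base of a marking at bounded distance from $m_0$ \cite[Prop.~3.1]{BKMM12}.
\end{enumerate}

We need the following properties of the hierarchies of Masur--Minsky.

\begin{theorem}[{\cite[\S\S4--6]{MM00}}]\label{thm:hierarchy}
There is $M\ge1$ such that for each $x\in G$ there is a finite set $\HH$ of geodesics $h$, lying in the curve graphs of pairwise distinct domains $D(h)$, with the following properties.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H:length} $|h|\le d_{D(h)}(1,x)+M$ for each $h$, and $\sum_h|h|\le M\,d(1,x)+M$.
\item\label{H:sub} To each $h$ with $D(h)\ne S$ one can assign $h'\in\HH$ with $D(h)\subsetneq D(h')$, in such a way that each $h'$ is used at most $M(|h'|+1)$ times.
\item\label{H:res} There is a sequence of clean markings from $m_0$ to $xm_0$ with at most $1+\sum_h|h|$ steps, each of length at most $M$ in the marking graph. The number of steps that change the base pants decomposition is at most the sum of $|h|$ over those $h$ with $D(h)$ non-annular.
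\end{enumerate}
\end{theorem}

Here \ref{H:length} is the large link lemma together with the efficiency of hierarchies, \ref{H:sub} comes from direct subordinacy, and \ref{H:res} is a resolution of the hierarchy.

\subsection{The factored metric and its asymptotic cones}

Let $[t]_K$ equal $t$ if $t\ge K$, and $0$ otherwise. Observe that
\begin{equation}\label{eq:threshold}
[t']_{K+2c}\le2[t]_K\quad\text{whenever }|t-t'|\le c.
\end{equation}
For $x,y\in G$ and a tile $V$, set
\[
\Sigma_K(x,y)=\sum_{U\text{ large}}[d_U(x,y)]_K,\qquad
\Sigma_K(x,y;V)=\sum_{U\text{ large},\ \overline U\ne V}[d_U(x,y)]_K .
\]
The function $\Sigma_K$ is left-invariant. The family of subsurfaces with no large component is closed under nesting, so one can form the \emph{factored space} of $G$ with respect to it. This is hierarchically hyperbolic, with the remaining subsurfaces as index set \cite[Prop.~2.4]{BHS17}. The distance formula and the coarse median of \cite[Thms~4.5,~7.3]{BHS19}, together with \cite[Thm~6.9]{Bow18}, give the following.

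\begin{theorem}\label{thm:factored}
There are a metric $\hat d$ on $G$, a ternary operation $\mu$, and a constant $K_0$ with the following properties.
\begin{enumerate}
\item The identity $(G,d)\to(G,\hat d)$ is coarsely Lipschitz. For each $K\ge K_0$, the functions $\hat d$ and $\Sigma_K$ agree up to multiplicative and additive errors depending on $K$.
\item For every large $U$, the quantity $d_U(x,\mu(x,y,z))$ is within $K_0$ of the Gromov product $\frac12\big(d_U(x,y)+d_U(x,z)-d_U(y,z)\big)$.
\item Every asymptotic cone of $(G,\hat d)$ is biLipschitz to a complete median metric space whose median is the ultralimit of $\mu$.
\end{enumerate}
\end{theorem}

The \emph{rank} of a median metric space is the supremal $m$ for which it contains a median subalgebra isomorphic to $\{0,1\}^m$. An $\mathbb R$--tree is \emph{furry} if every point has valence at least three.

\begin{theorem}[{Bowditch \cite[\S4]{Bow18}}]\label{thm:furry}
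Every biLipschitz embedding of a product of $k$ complete furry $\mathbb R$--trees in a complete median metric space of rank at most $k$ is a median homomorphism.
\end{theorem}

For a treatment of this phenomenon under weaker branching hypotheses, see \cite[\S\S8--9]{BBP26}.

\section{Counting in the Torelli group}\label{sec:count}

In this section we show that few elements of $\I$ are short for $\hat d$ (Proposition~\ref{prop:count}). The analogous statement for $G$ is false, because a one-holed torus supports a free group that is bounded for $\hat d$. So we first show that paths in $\I$ move slowly in one-holed tori.

\begin{lemma}\label{lem:torus}
For each $\eta>0$ there is $C$ such that $d_W(x,y)\le\eta\,d_\I(x,y)+C$ for all $x,y\in\I$ and all one-holed tori $W$.
\end{lemma}

\begin{proof}
Fix an integer $r\ge2B/\eta$. Call $z\in\I$ \emph{near} if $d_U(z,\partial W)\le Br+2B$ for every domain $U$ cut by $\partial W$. If $z$ is not near, then \ref{P:hyp} and \ref{P:pin} give $d_W(z,z')\le2B$ whenever $d_\I(z,z')\le r$.

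We claim that any two near points $z,z'$ satisfy $d_W(z,z')\le D$, where $D$ depends only on $r$. By \ref{P:finite}, the tori $W_1=z^{-1}W$ and $W_2=z'^{-1}W$ belong to a finite set depending only on $r$. The element $u=z^{-1}z'\in\I$ sends $W_2$ to $W_1$, and $d_W(z,z')=d_{W_1}(1,u)$. Any other element of $\I$ sending $W_2$ to $W_1$ has the form $vu$, where $v\in\I$ preserves $W_1$. By \ref{I:torus}, the markings $um_0$ and $vum_0$ have the same projection to $W_1$. Thus $d_{W_1}(1,u)$ depends only on the pair $(W_1,W_2)$, and the claim follows.

Take a $d_\I$--geodesic from $x$ to $y$, of length $n$. Before its first near point and after its last, it moves by at most $2B$ in $W$ for every $r$ steps. Hence $d_W(x,y)\le2B(\frac nr+2)+D$. The same bound holds if it has no near point.
\end{proof}

The error can be shared among many tori, because a path cannot move in two overlapping tori at once.

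\begin{lemma}\label{lem:tori}
For each $\eta>0$ there is $C_\eta$ such that, for every $x\in\I$ and every finite set $\mathcal T$ of one-holed tori,
\[
\sum_{W\in\mathcal T}d_W(1,x)\le\eta\,d_\I(1,x)+C_\eta|\mathcal T|.
\]
\end{lemma}

\begin{proof}
We can assume that $d_W(1,x)>4B$ for all $W\in\mathcal T$. Let $1=x_0,\dots,x_n=x$ be a $d_\I$--geodesic. For $W\in\mathcal T$, let $s_W$ be the last index with $d_W(x_0,x_{s_W})\le2B$, and let $t_W$ be the first later index with $d_W(x_{t_W},x_n)\le2B$. Let $J_W$ be the set of integers strictly between them.

Suppose that $W$ and $W'$ overlap and $u\in J_W\cap J_{W'}$. By \ref{P:beh} we can assume that $d_W(x_u,\partial W')\le B$. Since $u\in J_W$, both $d_W(x_0,\partial W')$ and $d_W(x_n,\partial W')$ exceed $B$. Applying \ref{P:beh} to $x_0$ and $x_n$ gives $d_{W'}(x_0,x_n)\le2B$, a contradiction.

Distinct one-holed tori either overlap or are disjoint, and at most $g$ are pairwise disjoint. Therefore $\sum_W|J_W|\le gn$. By Lemma~\ref{lem:torus} with constant $\eta/g$, we have $d_W(1,x)\le4B+\frac\eta g(|J_W|+1)+C$. Now sum over $W$.
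\end{proof}

\begin{proposition}\label{prop:count}
For each $\delta>0$ there are $\eps>0$ and $C$ such that, for all $n\ge1$,
\[
\big|\{x\in\I\,:\,d_\I(1,x)\le n,\ \Sigma_{K_0}(1,x)\le\eps n\}\big|\le Ce^{\delta n}.
\]
\end{proposition}

\begin{proof}
Let $x$ belong to this set, with $\eps$ still to be chosen, and let $\HH$ be given by Theorem~\ref{thm:hierarchy}.

Let $a_j$ be the sum of $|h|+1$ over those $h\in\HH$ for which $D(h)$ is large and has complexity at least $j$. Here the complexity is the number of curves in a pants decomposition. A domain that properly contains a non-annular domain is large and has greater complexity. By \ref{H:sub}, the sum $a_j$ therefore has at most $1+Ma_{j+1}$ terms, and \ref{H:length} gives
\[
a_j\le\Sigma_{K_0}(1,x)+(K_0+M+1)(1+Ma_{j+1}).
\]
By descending induction, $a_1\le C_1(\eps n+1)$ for a constant $C_1$. By \ref{H:sub} again, at most $Ma_1$ geodesics of $\HH$ are supported in one-holed tori. Lemma~\ref{lem:tori} and \ref{H:length} now show that, for each $\eta>0$, the total length of the non-annular geodesics is at most
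\[
b=\eta n+C'_\eta(\eps n+1),
\]
where $C'_\eta$ depends only on $\eta$.

The sequence of markings in \ref{H:res} thus has at most $N=3Mn$ steps, and it splits into at most $b+1$ runs on which the base is constant. A clean marking with a given base is determined, up to boundedly many choices, by its $3g-3$ twisting numbers. So there is a constant $A\ge1$ with the following property: given the first marking of a run with $\ell$ steps, there are at most $(\ell+2)^A$ possibilities for its last marking together with the first marking of the next run.

For $s>0$, set $Z_s=\sum_{\ell\ge0}(\ell+2)^Ae^{-s\ell}$, so that $2\le Z_s<\infty$. The number of possibilities for $xm_0$ is at most
\[
\sum_{j\le b+1}\ \sum_{\ell_1+\dots+\ell_j\le N}\ \prod_{i=1}^j(\ell_i+2)^A
\ \le\ e^{sN}\sum_{j\le b+1}Z_s^{\,j}\ \le\ 2e^{sN}Z_s^{\,b+1}.
\]
First choose $s$ with $3Ms\le\delta/3$, then $\eta$ with $\eta\log Z_s\le\delta/3$, and then $\eps$ with $\eps C'_\eta\log Z_s\le\delta/3$. The result follows, because $m_0$ has finite stabiliser.
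\end{proof}

\section{Coming back from the cone}\label{sec:cone}

Here we show that a map of a product of sparse trees that is undistorted for $\hat d$ determines a tiling (Proposition~\ref{prop:spread}). The tiling is read off from the coordinate rays, in the following sense.

\begin{definition}[Host]
A tile $V$ is the \emph{host} of a sequence $(x_n)_{n\ge0}$ in $G$ if $\liminf\frac1n\hat d(x_0,x_n)>0$ and $\Sigma_K(x_0,x_n;V)=o(n)$ for some $K$.
\end{definition}

If $V\ne V'$, then $\Sigma_K(x,y)\le\Sigma_K(x,y;V)+\Sigma_K(x,y;V')$. By Theorem~\ref{thm:factored}, a sequence therefore has at most one host. By \ref{P:hyp} and \eqref{eq:threshold}, moving the terms of a sequence a bounded $d$--distance does not change its host.

\subsection{Cubes in the cone}

Set $K_1=\max\{10B,40K_0\}$. Let $X$ be an asymptotic cone of $(G,\hat d)$, with ultrafilter $\omega$ and scaling sequence $(R_n)$. In this subsection, limits and the notation $o(R_n)$ refer to $\omega$.

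\begin{lemma}\label{lem:cube}
Let $m\ge2$. Suppose that the sequences $(x^n_\sigma)$, for $\sigma\subseteq\{1,\dots,m\}$, represent the vertices of a median $m$--cube in $X$. Then $m\le k$, so $X$ has rank at most $k$.

If $m=k$, then for $\omega$--almost all $n$ there is a tiling $V_1^n,\dots,V_k^n$ such that $\Sigma_{K_1}(x^n_\varnothing,x^n_{\{i\}};V^n_i)=o(R_n)$ for each $i$.
\end{lemma}

\begin{proof}
We drop the index $n$. A \emph{corner} is a triple $(x,y,z)$ of the given points such that $y$ and $z$ correspond to distinct neighbours of $x$ in the cube. Each corner satisfies $\hat d(x,\mu(x,y,z))=o(R_n)$. For a large domain $U$, let $e_U$ be the maximum, over all corners, of the Gromov product in $U$ of $y$ and $z$ based at $x$. Say that $U$ is \emph{$i$--dominant} if
\[
d_U(x_\varnothing,x_{\{i\}})\ge\max\{K_1,20e_U\}.
\]

Suppose that $d_U(x_\varnothing,x_{\{i\}})\ge K_1$ but $U$ is not $i$--dominant. Then $e_U\ge2K_0$. By Theorem~\ref{thm:factored}, some corner has $d_U(x,\mu(x,y,z))\ge e_U/2\ge K_0$, and so
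\[
d_U(x_\varnothing,x_{\{i\}})\le40\,[d_U(x,\mu(x,y,z))]_{K_0}.
\]
Summing over $U$ and over the corners, we see that the domains that are not $i$--dominant contribute $o(R_n)$ to $\Sigma_{K_1}(x_\varnothing,x_{\{i\}})$. The whole sum is comparable to $R_n$. Hence, for $\omega$--almost all $n$, there is an $i$--dominant domain $U_i$ for each $i$.

\medskip\noindent\textbf{Claim:} If $i\ne j$, if $U$ is $i$--dominant, and if $U'$ is $j$--dominant, then $U$ and $U'$ are disjoint.

\medskip\noindent\emph{Proof of Claim.}
Write $x=x_\varnothing$, $y=x_{\{i\}}$, $z=x_{\{i,j\}}$, and $w=x_{\{j\}}$. Adding the bounds on the four Gromov products gives
\[
d_U(x,z)+d_U(y,w)\ge d_U(x,y)+d_U(y,z)+d_U(z,w)+d_U(w,x)-4e_U.
\]
By \ref{P:hyp}, one of the sums $d_U(x,y)+d_U(z,w)$ and $d_U(x,w)+d_U(y,z)$ is at most $4e_U+B$. It cannot be the first, because $U$ is $i$--dominant. Together with the symmetric argument for $U'$, this shows that
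\begin{equation}\label{eq:thin}
\begin{split}
d_U(x,w)+d_U(y,z)&\le\tfrac15d_U(x,y)+B,\\
d_{U'}(x,y)+d_{U'}(w,z)&\le\tfrac15d_{U'}(x,w)+B.
\end{split}
\end{equation}
Since $K_1\ge10B$, these inequalities imply that $U\ne U'$. The second also gives $d_{U'}(y,z)\ge\frac45d_{U'}(x,w)-B>2B$.

If $U$ and $U'$ are not disjoint, then by symmetry we can assume that $\partial U'$ cuts $U$. One of $d_U(x,\partial U')$ and $d_U(y,\partial U')$ is at least $\frac12d_U(x,y)$, which exceeds $\frac15d_U(x,y)+2B$. By \eqref{eq:thin} and \ref{P:pin}, either $d_{U'}(x,w)\le2B$ or $d_{U'}(y,z)\le2B$. Both are false. \hfill$\diamondsuit$

\medskip
The domains $U_1,\dots,U_m$ are therefore pairwise disjoint, so $m\le k$ by Lemma~\ref{lem:tilings}. If $m=k$, then the closures $V_i=\overline U_i$ form a tiling. Replacing $U_i$ by any other $i$--dominant domain $U$ also yields a tiling, with the same $k-1$ remaining tiles, so $\overline U=V_i$. Thus no $i$--dominant domain contributes to $\Sigma_{K_1}(x_\varnothing,x_{\{i\}};V_i)$.
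\end{proof}

\subsection{Products of sparse trees}

Let $\Theta$ be the rooted tree in which a vertex has two children if its height is a perfect square, and one child otherwise. It has at most $(R+1)2^{\sqrt R+1}$ vertices of height at most $R$.

Every asymptotic cone of $\Theta$ based at the root is a complete furry $\mathbb R$--tree. Indeed, a vertex of height $O(R)$ has four descendants of equal height within distance $O(\sqrt R)$, and each of them starts an infinite ray going away from the root.

Give $\Theta^k$ the $\ell^1$ metric, and let $o$ be the point whose coordinates are all the root. Fix a ray $\rho$ in $\Theta$ starting at the root.

\begin{definition}[Spread]
A map $\Phi$ from the vertices of $\Theta^k$ to $G$ is \emph{$(L,\eps,R_0)$--spread} if it is $L$--Lipschitz for $d$ and
\[
\Sigma_{K_0}(\Phi(p),\Phi(p'))\ge\eps\,d(p,p')
\]
whenever $R\ge R_0$ is an integer, $p$ and $p'$ lie within distance $R$ of $o$, and $d(p,p')\ge R^{2/3}$.

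The \emph{$i$th axis} of $\Phi$ is the sequence $(x_i(R))_{R\ge0}$, where $x_i(R)$ is the image of the point with $i$th coordinate $\rho(R)$ and all other coordinates at the root.
\end{definition}

\begin{proposition}\label{prop:spread}
For all $L$, $\eps>0$, and $R_0$ there is a finite set $\A$ of tiles such that the following holds. If $\Phi$ is $(L,\eps,R_0)$--spread, then its axes have hosts $V_1,\dots,V_k$. These form a tiling, and $\Phi(o)^{-1}V_i\in\A$ for all $i$.
\end{proposition}

\begin{proof}
Write $x=\Phi(o)$. We first show that for each $\theta>0$ there is $R(\theta)$, independent of $\Phi$, such that for every $R\ge R(\theta)$ some tiling $V_1,\dots,V_k$ satisfies
\begin{equation}\label{eq:scale}
\Sigma_{K_1}(x,x_i(R);V_i)\le\theta R\quad\text{for all }i.
\end{equation}

If not, then there are $(L,\eps,R_0)$--spread maps $\Phi_n$ and scales $R_n\to\infty$ for which this fails. Take asymptotic cones with scaling sequence $(R_n)$, based at $o$ and at $(\Phi_n(o))$. Since $R^{2/3}=o(R)$, the maps $\Phi_n$ induce a biLipschitz embedding of a product of $k$ complete furry $\mathbb R$--trees in an asymptotic cone $X$ of $(G,\hat d)$. By Lemma~\ref{lem:cube}, the rank of $X$ is at most $k$, so the embedding is a median homomorphism by Theorem~\ref{thm:furry}. The points whose coordinates are each either the root or $\rho(R_n)$ define a median $k$--cube in the domain, and hence in $X$. The second part of Lemma~\ref{lem:cube} now gives \eqref{eq:scale} for $\omega$--almost all $n$, a contradiction.

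Next we compare consecutive scales. Let $c=BL+B$ and $K_2=K_1+2c$. Since $\Phi$ is spread, Theorem~\ref{thm:factored} provides $c_1>0$ and $R'\ge1$, independent of $\Phi$, such that $\Sigma_{K_2}(x,x_i(R))\ge c_1R$ for all $R\ge R'$. Set $\theta_0=c_1/6$. Let $R\ge R'$ and $R^*\in\{R,R+1\}$, and suppose that distinct tiles $V$ and $V^*$ satisfy
\[
\Sigma_{K_1}(x,x_i(R);V)\le\theta_0R,\qquad\Sigma_{K_1}(x,x_i(R^*);V^*)\le\theta_0R^*.
\]
Every large domain is counted in at least one of these two sums. By \ref{P:hyp} and \eqref{eq:threshold},
\[
c_1R\le\Sigma_{K_2}(x,x_i(R))\le\theta_0R+2\theta_0R^*\le5\theta_0R,
\]
which is impossible.

Let $R_1$ be an integer larger than $R'$ and $R(\theta_0)$. We have shown that, for $R\ge R_1$, the tiling satisfying \eqref{eq:scale} with $\theta=\theta_0$ is unique and does not depend on $R$. By uniqueness, it also satisfies \eqref{eq:scale} for each smaller $\theta$ once $R$ is large. So $V_i$ is the host of the $i$th axis.

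Finally, $\Sigma_{K_1}(x,x_i(R_1))\ge c_1R_1>\theta_0R_1$, so some large $U$ with $\overline U=V_i$ has $d_U(x,x_i(R_1))\ge K_1$. The element $u=x^{-1}x_i(R_1)$ lies in the ball of radius $LR_1$, and for each such $u$ only finitely many large domains $U'$ have $d_{U'}(1,u)\ge K_1$. Thus $x^{-1}U$ belongs to a finite set independent of $\Phi$, and so does $x^{-1}V_i$.
\end{proof}

\section{Random subtrees} \label{sec:random}

We now show that every regular map from $\B^k$ has many restrictions that are spread. Identify $\B$ with the set of finite words in two letters, rooted at the empty word. Give the set of infinite words the fair coin-tossing measure.

Take $k$ copies of $\Theta$, and label their edges by independent, uniformly random letters. Reading labels from the root defines a random 1--Lipschitz map $\iota\colon\Theta^k\to\B^k$. The words read along the $k$ copies of $\rho$ are independent and have the coin-tossing law.

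\begin{lemma}\label{lem:random}
For each $L$ there is $\eps>0$ such that, for every $L$--regular map $f\colon\B^k\to\I$, the probability that $f\iota$ is $(L,\eps,R_0)$--spread tends to $1$ as $R_0\to\infty$, uniformly in $f$.
\end{lemma}

\begin{proof}
Let $\Phi=f\iota$, which is $L$--Lipschitz for $d_\I$ and hence for $d$. Apply Proposition~\ref{prop:count} with $\delta=\frac{\log2}{4kL}$, obtaining $\eps$ and $C$. We can assume that $L\ge1$.

Let $p,p'\in\Theta^k$ be at distance $D\ge1$. In some coordinate $i$ their distance is at least $D/k$. Let $q$ be the last common ancestor of $p_i$ and $p_i'$. After exchanging $p$ and $p'$, the path from $q$ to $p_i$ has length $m\ge D/2k$. Condition on all labels except those on this path. Then $\Phi(p')$ is determined, whereas $\iota(p)$ is uniformly distributed on a set of $2^m$ points. So $\Phi(p)$ takes any given value with probability at most $L2^{-m}$.

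We always have $d_\I(\Phi(p),\Phi(p'))\le LD$. By Proposition~\ref{prop:count}, at most $Ce^{\delta LD}=C2^{D/4k}$ of the possible values of $\Phi(p)$ satisfy $\Sigma_{K_0}(\Phi(p),\Phi(p'))\le\eps D$. This inequality therefore holds with probability at most $CL2^{-D/4k}$.

By the bound on the growth of $\Theta$, the probability that $\Phi$ is not $(L,\eps,R_0)$--spread is at most
\[
\sum_{R\ge R_0}\big((R+1)2^{\sqrt R+1}\big)^{2k}\,CL\,2^{-R^{2/3}/4k}.
\]
This is the tail of a convergent series.
\end{proof}

Given $f\colon\B^k\to\I$ and an infinite word $w$, the \emph{ray of $w$ in the $i$th factor} is the sequence $f(\varnothing,\dots,w|_n,\dots,\varnothing)$. Here $w|_n$ is the prefix of length $n$, placed in the $i$th coordinate.

\begin{theorem}\label{thm:products}
For each $L$ there is a finite set $\A_L$ of tiles such that, for every $L$--regular map $f\colon\B^k\to\I$, there is a tiling $V_1,\dots,V_k$ with the following properties.
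\begin{enumerate}
\item For each $i$, almost every ray in the $i$th factor has host $V_i$.
\item For all $p\in\B^k$ and all $i$, we have $f(p)^{-1}V_i\in\A_L$.
\end{enumerate}
\end{theorem}

We call $V_i$ the \emph{host of the $i$th factor}. It depends only on the restriction of $f$ to that factor.

\begin{proof}
By Lemma~\ref{lem:random}, almost surely $f\iota$ is $(L,\eps,R_0)$--spread for some $R_0$. Its axes are rays of independent random words $w_1,\dots,w_k$. By Proposition~\ref{prop:spread}, for almost every $(w_1,\dots,w_k)$ these rays have hosts $V_1(w_1),\dots,V_k(w_k)$ that form a tiling. Any $k-1$ tiles of a tiling determine the last, so by Fubini's theorem each $V_i(w_i)$ is almost surely constant. This proves the first statement.

Choose $R_0$, depending only on $L$, so that $f\iota$ is $(L,\eps,R_0)$--spread with probability at least $\frac12$. Let $\A_L$ be the corresponding set from Proposition~\ref{prop:spread}. We obtain the second statement when $p$ is the root.

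For general $p$, consider the $L$--regular map $q\mapsto f(p_1q_1,\dots,p_kq_k)$. Its ray of $w$ in the $i$th factor stays a bounded distance from the ray of $p_iw$ for $f$. The words beginning with $p_i$ have positive measure, so the two maps have the same hosts. The case of the root therefore applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:products}]
The first statement is contained in Theorem~\ref{thm:products}. If $f(p)^{-1}\tau=f(p')^{-1}\tau$, then $f(p)$ and $f(p')$ lie in the same right coset of the stabiliser of $\tau$. So the image lies in finitely many right cosets, each of which is at finite Hausdorff distance from the stabiliser.

Suppose that there is a regular map $\B^{k+1}\to\I$. Restricting to $k$ factors at a time, we find hosts $V_1,\dots,V_{k+1}$, any $k$ of which form a tiling. Both $V_1$ and $V_{k+1}$ complete $V_2,\dots,V_k$ to a tiling, so they are equal. But they are distinct members of the tiling obtained by omitting $V_2$.
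\end{proof}

\section{Induced maps of tiles}\label{sec:induced}

In this section we apply Theorem~\ref{thm:products} to the products of free groups supported on tilings. For a subgroup $H\le\I$ and a finite set $A$ of tiles or multicurves, write $H_A$ for the group of elements of $H$ that preserve each member of $A$. By \ref{I:power}, a subgroup of $H$ that lies in a finite neighbourhood of $H_A$ is contained in $H_A$.

\begin{proposition}\label{prop:induced}
Let $H$ be full, and let $f\colon H\to\I$ be a coarse embedding. There is a map $\phi$ from tiles to tiles that sends each tiling bijectively to a tiling, and has the following property. For each tile $W$ there is a finite set $\A(W)$, depending only on $W$, $H$, and the control functions of $f$, such that
\begin{equation}\label{eq:uniform}
f(x)^{-1}\phi(xW)\in\A(W)\quad\text{for all }x\in H.
\end{equation}
\end{proposition}

\begin{proof}
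Let $W_1,\dots,W_k$ be a tiling. For each $i$, choose a basis of a rank-two free subgroup $F_i\le H\cap\Mod(W_i)$, and identify $\B$ with the positive words in it. The groups $F_i$ commute and have trivial centre, so they generate their direct product. Hence, for every $x\in H$, the map
\[
f_x\colon\B^k\to\I,\qquad f_x(w_1,\dots,w_k)=f(xw_1\cdots w_k)
\]
is $L$--regular, where $L$ depends only on the bases and the control functions.

Define $\phi(W_1)$ to be the host of the first factor for $f_1$. It depends only on the basis of $F_1$, so it does not depend on the rest of the tiling. It is also determined by the hosts of the other factors, so it does not depend on $F_1$ or its basis. Thus $\phi$ is well defined, and it sends tilings to tilings.

For fixed $x\in H$, the points $f(xw)$ and $f(xwx^{-1})$ are at a distance that is bounded independently of $w\in F_1$. Since $xF_1x^{-1}\le H\cap\Mod(xW_1)$, the host of the first factor for $f_x$ is $\phi(xW_1)$. Theorem~\ref{thm:products} now gives $f(x)^{-1}\phi(xW_1)\in\A_L$.
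\end{proof}

\begin{proposition}\label{prop:stabilisers}
Let $f\colon H\to H'$ be a coarse equivalence between full subgroups. The induced map $\phi$ is a bijection, and both $\phi$ and $\phi^{-1}$ send tilings to tilings. For every finite set $A$ of tiles, $f(H_A)$ is at finite Hausdorff distance from $H'_{\phi(A)}$.
\end{proposition}

\begin{proof}
If $x\in H_W$, then \eqref{eq:uniform} says that $f(x)^{-1}\phi(W)$ lies in a finite set. So $f(H_W)$ lies in finitely many right cosets of $H'_{\phi(W)}$, and hence in a finite neighbourhood of that group. The same applies to a coarse inverse $\bar f$ of $f$, with induced map $\psi$. Writing $\beta=\psi\phi$, we conclude that $H_W\le H_{\beta(W)}$ for every tile $W$.

Let $\tau$ be a tiling containing $W$. Since $H$ is full, for each tile of $\tau$ the group $H_W$ contains an element that is pseudo-Anosov on that tile. By \ref{I:form}, the boundary of $\beta(W)$ cuts no tile of $\tau$. Thus $\beta(W)$ is a union of tiles of $\tau$, and by Euler characteristic it is one of them. As $\beta$ sends tilings bijectively to tilings, it permutes the members of each tiling. In particular, $\beta^{k!}$ is the identity.

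By symmetry, $\phi\psi$ also permutes the members of each tiling. So $\phi$ is a bijection, and every tiling $\tau$ is the $\phi$--image of the tiling $\psi(\tau)$.

Since $\beta$ has finite order, the inclusions $H_W\le H_{\beta(W)}$ are equalities. Hence $\bar f(H'_{\phi(W)})$ lies in a finite neighbourhood of $H_W$. This proves the last statement for a single tile, and the general case follows by taking coarse intersections.
\end{proof}

\section{The rigidity theorems}\label{sec:rigidity}

It remains to recognise $\phi$ as a mapping class. For $\I$ and $\K$ we do this by finding the twist subgroups. A general full subgroup may contain no multitwists, and there we work directly with tiles.

\subsection{The Torelli group and the Johnson kernel}

A \emph{bounding pair} is a pair $\{a,b\}$ of disjoint, distinct, nonseparating curves whose union separates $S$. Let $\Gamma(\I)$ be the graph whose vertices are the separating curves and the bounding pairs, with distinct vertices adjacent if they have intersection number zero. Let $\Gamma(\K)$ be the subgraph spanned by the separating curves.

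\begin{theorem}[{Kida \cite{Kid11}; see also \cite{FI05,BM04}}]\label{thm:kida}
For $g\ge3$, every automorphism of $\Gamma(\I)$ or of $\Gamma(\K)$ is induced by an element of $G^\pm$.
\end{theorem}

For a vertex $v$, let $T_v$ be the twist about $v$ if $v$ is a curve, and let $T_v=T_aT_b^{-1}$ if $v=\{a,b\}$. The support of a nontrivial multitwist in $\I$ contains a separating curve or a bounding pair \cite{Vau02}. The support of a multitwist in $\K$ consists of separating curves \cite[Thm~A.1]{BBM10}.

\begin{lemma}\label{lem:twists}
Let $H$ be $\I$ or $\K$. The infinite cyclic groups of the form $H_A$, where $A$ is a finite set of tiles, are exactly the groups $\langle T_v\rangle$ for $v$ a vertex of $\Gamma(H)$.
\end{lemma}

\begin{proof}
Suppose that $H_A=\langle x\rangle$ is infinite cyclic. If $x$ is pseudo-Anosov on a domain $U$, then $U$ is large by \ref{I:torus}, and no boundary curve of a tile in $A$ cuts $U$. But then $H_A$ contains $H\cap\Mod(U)$, which is not abelian. So $x$ is a multitwist. Its support contains a vertex $v$ of $\Gamma(H)$ and is disjoint from the boundaries of the tiles in $A$. Hence $T_v\in H_A$, so $x$ is supported on $v$ and $H_A=\langle T_v\rangle$.

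Conversely, let $v$ be a vertex, and let $Z$ be a component of $S\ssm v$ that is not a one-holed torus. We claim that there is a tile whose boundary is disjoint from $v$ and cuts $Z$.

If $v$ is a curve, then $Z$ has genus at least two, and so contains a two-holed torus with connected complement. If $v=\{a,b\}$, then choose a nonseparating arc from $a$ to itself on each side of $v$. A regular neighbourhood of the union of $a$ and these two arcs is a four-holed sphere with connected complement. In both cases Lemma~\ref{lem:tilings} shows that we have found a suitable tile.

Add to this tile its image under a high power of a pseudo-Anosov class of $Z$. Doing this for each $Z$, we obtain a finite set $A$ of tiles whose boundaries are disjoint from $v$ and fill every component of $S\ssm v$ other than a one-holed torus. By \ref{I:fill} and \ref{I:torus}, every element of $H_A$ is a multitwist about $v$. Such a multitwist lies in $\I$ exactly when it is a power of $T_v$.
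\end{proof}

\begin{proposition}\label{prop:curves}
Let $H$ be $\I$ or $\K$, and let $f\colon H\to H$ be a coarse equivalence. There is $\gamma\in G^\pm$ such that, for each vertex $v$ of $\Gamma(H)$, the vertices $f(x)^{-1}\gamma xv$ with $x\in H$ lie in a finite set depending only on $v$ and the control functions of $f$.
\end{proposition}

\begin{proof}
Given $v$, choose $A$ with $H_A=\langle T_v\rangle$. By Proposition~\ref{prop:stabilisers}, the torsion-free group $H_{\phi(A)}$ is coarsely equivalent to $\mathbb Z$, so it is infinite cyclic. By Lemma~\ref{lem:twists} it equals $\langle T_{\phi_*v}\rangle$ for some vertex $\phi_*v$. This vertex is characterised by the fact that $f(\langle T_v\rangle)$ is at finite Hausdorff distance from $\langle T_{\phi_*v}\rangle$. Applying the same construction to a coarse inverse shows that $\phi_*$ is a bijection.

For $x\in H$ we have $H_{xA}=\langle T_{xv}\rangle$. So $f(x)^{-1}\phi_*(xv)$ is the vertex whose twist generates the stabiliser in $H$ of $f(x)^{-1}\phi(xA)$. By \eqref{eq:uniform}, it lies in a finite set depending only on $v$ and the control functions.

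Taking $x\in H_v$, we see that $f(H_v)$ lies in a finite neighbourhood of $H_{\phi_*v}$. Two vertices $v,v'$ have intersection number zero if and only if $T_{v'}\in H_v$. In that case $\langle T_{\phi_*v'}\rangle$ lies in a finite neighbourhood of $H_{\phi_*v}$, and so is contained in it. Thus $\phi_*$ preserves adjacency, as does its inverse. By Theorem~\ref{thm:kida}, it is induced by some $\gamma\in G^\pm$.
\end{proof}

\subsection{Full subgroups}

We use the following case of a theorem of Brendle--Margalit. In their terminology, the hypotheses give a connected complex of regions with a small vertex and with no holes or corks.

\begin{theorem}[{\cite[Thm~1.7]{BM19}}]\label{thm:bm}
Let $\RR$ be a $G^\pm$--invariant set of non-annular domains, regarded as a graph in which disjoint domains are adjacent. Suppose that:
\begin{itemize}
\item the graph $\RR$ is connected;
\item some member of $\RR$ lies in a subsurface of genus less than $g/3$ with connected boundary;
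\item every complementary component of every member of $\RR$ contains a member of $\RR$.
\end{itemize}
Then every automorphism of $\RR$ is induced by an element of $G^\pm$.
\end{theorem}

From now on, $\RR$ is the set of tiles with connected complement.

\begin{proposition}\label{prop:regions}
Let $g\ge7$, and let $f\colon H\to H'$ be a coarse equivalence between full subgroups. There is $\gamma\in G^\pm$ such that $\phi(W)=\gamma W$ for all $W\in\RR$.
\end{proposition}

\begin{proof}
Write $W\sim W'$ if $W$ and $W'$ are distinct members of a common tiling. By Proposition~\ref{prop:stabilisers}, $\phi$ is an automorphism of the graph defined by $\sim$. Let $\operatorname{Lk}W$ be the subgraph spanned by the neighbours of $W$.

If $S\ssm W$ is disconnected, then its components can be tiled independently, so $\operatorname{Lk}W$ is a nontrivial join. Suppose instead that $Z=S\ssm W$ is connected. Given two members of $\operatorname{Lk}W$, a high power of a pseudo-Anosov class of $Z$ moves one of them to a member that overlaps both. So $\operatorname{Lk}W$ is not a join. This shows that $\phi(\RR)=\RR$.

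Let $W\in\RR$. Choose a finite set $A\subset\operatorname{Lk}W$ such that the boundaries of the tiles in $A$ fill $S\ssm W$ and those of the tiles in $\phi(A)$ fill $S\ssm\phi(W)$. By \ref{I:fill}, we have $H_A=H\cap\Mod(W)$ and $H'_{\phi(A)}=H'\cap\Mod(\phi(W))$. As $H$ is full, a tile $W'\ne W$ is disjoint from $W$ if and only if $H_A\le H_{W'}$. The corresponding statement holds in $H'$. By Proposition~\ref{prop:stabilisers}, $\phi$ is therefore an automorphism of the graph $\RR$.

We now check the hypotheses of Theorem~\ref{thm:bm}. Let $Y$ be the union of the first two handles of $S$, a subsurface of genus $2<g/3$ with connected boundary. It contains a two-holed torus $W_0\in\RR$. The complement of any member of $\RR$ is connected and has genus at least $g-3$, so it contains a translate of $W_0$. It remains to see that the orbit $GW_0$ lies in one component of $\RR$.

Each of Lickorish's generators of $G$ is a twist $T$ about a curve that either misses $Y$ or lies in the first three handles. In the first case $TW_0=W_0$. In the second, $W_0$ and $TW_0$ are both disjoint from a translate of $W_0$ in the remaining handles. So every generator preserves the component of $W_0$.
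\end{proof}

\subsection{Proofs of the main theorems}

\begin{theorem}\label{thm:main}
Suppose either that $g\ge3$ and $H=H'\in\{\I,\K\}$, or that $g\ge7$ and $H,H'$ are full. For every coarse equivalence $f\colon H\to H'$ there is a unique $\gamma\in G^\pm$ such that
\[
\sup_{x\in H}d(f(x),\gamma x)<\infty.
\]
The supremum is bounded in terms of $H$ and the control functions of $f$.
\end{theorem}

\begin{proof}
Let $\mathcal V$ be the vertex set of $\Gamma(H)$ in the first case, and let $\mathcal V=\RR$ in the second. By Proposition~\ref{prop:curves}, or by Proposition~\ref{prop:regions} and \eqref{eq:uniform}, there is $\gamma$ with the following property. For each $v\in\mathcal V$, the element $u_x=f(x)^{-1}\gamma x$ sends $v$ into a finite set that depends only on $v$, $H$, and the control functions.

Fix finitely many members of $\mathcal V$ whose curves fill $S$. Their common stabiliser in $G^\pm$ is finite. Hence $u_x$ lies in a finite set depending only on $H$ and the control functions, and this bounds $d(f(x),\gamma x)=d(1,u_x)$.

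Suppose that $\gamma'$ also works, and let $\zeta=\gamma^{-1}\gamma'$. The conjugates $x^{-1}\zeta x$ with $x\in H$ form a finite set, so $\zeta$ centralises a finite-index subgroup of $H$. That subgroup is full, so $\zeta$ preserves every large domain. In particular, it preserves the complement of every nonseparating curve. Since $g\ge3$, this forces $\zeta=1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{mthm:torelli} and~\ref{mthm:full}]
The maps $x\mapsto\gamma x$ and $x\mapsto\gamma x\gamma^{-1}$ are at finite distance. So Theorem~\ref{thm:main} shows that every coarse equivalence $H\to H'$ is at finite distance from conjugation by a unique $\gamma\in G^\pm$. The subgroups $\gamma H\gamma^{-1}$ and $H'$ are then at finite Hausdorff distance, and hence commensurable. Conversely, commensurable groups are coarsely equivalent.

If $H$ is $\I$ or $\K$, then $H$ is normal in $G^\pm$. Points of $H$ at bounded $d$--distance are at bounded distance in the word metric of $H$. Thus conjugation defines an isomorphism $G^\pm\to\mathrm{QI}(H)$.

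Finally, suppose that $H$ is finitely generated, and let $q\colon\Lambda\to H$ be a quasiisometry with quasiinverse $\bar q$. For $\lambda\in\Lambda$, set $f_\lambda(x)=q(\lambda\bar q(x))$. These are quasiisometries of $H$ with uniform constants, and $f_\lambda f_{\lambda'}$ is at finite distance from $f_{\lambda\lambda'}$. Let $\gamma_\lambda$ be the element given by Theorem~\ref{thm:main} for $f_\lambda$. By uniqueness, $\lambda\mapsto\gamma_\lambda$ is a homomorphism.

By the uniform bound, $d(\gamma_\lambda,f_\lambda(1))$ is bounded independently of $\lambda$. The map $\lambda\mapsto f_\lambda(1)$ is a quasiisometry $\Lambda\to H$. It follows that the homomorphism has finite kernel, and that its image is at finite Hausdorff distance from $H$. The image is therefore commensurable with $H$.
\end{proof}

\end{document}
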